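\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ev}{\mathbf{e}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Cartan actions which are not rigid]
{Cartan $C^1$-actions on tori which are not rigid, and the critical regularity for rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37C85; secondary 37D20, 37C15, 37A40.}
\keywords{Anosov action, rigidity, modulus of continuity, Riesz product}

\begin{abstract}
We show that differentiable rigidity and measure rigidity of higher rank Anosov actions both fail in class $C^1$. For Cartan actions on tori we determine the moduli of continuity of the derivative for which each of them holds. The two thresholds are different. The Lyapunov exponents remain rigid in class $C^1$.
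\end{abstract}

\maketitle

\section{Introduction}

Commuting hyperbolic diffeomorphisms are much harder to deform than a single one. The basic example is a {\em linear Cartan action}: a homomorphism $\rho\colon\Z^{d-1}\to GL(d,\Z)$, $d\geq3$, such that $\rho(a)$ is ergodic on $\T^d$ for every $a\neq0$. It is diagonalizable over $\R$, and each of its $d$ eigenlines is the unstable space of some $\rho(a_i)$. By a {\em Cartan action} modelled on $\rho$ we mean an action $\alpha=g\rho g^{-1}$ by $C^1$-diffeomorphisms, where $g$ is a homeomorphism of $\T^d$, such that $\alpha(a_1),\dots,\alpha(a_d)$ are Anosov for some choice of the $a_i$. By structural stability, every action which is $C^1$-close to $\rho$ on generators is of this kind. The conjugacy $g$ is unique up to an affine map \cite{W}.

For smooth actions $g$ is a diffeomorphism. Local versions of this {\em differentiable rigidity} are due to Hurder \cite{H}, Katok and Lewis \cite{KL}, and Katok and Spatzier \cite{KS2}. Global versions are due to Rodriguez Hertz \cite{RH} and, for general higher rank actions on tori, to Fisher, Kalinin and Spatzier \cite{FKS} and Rodriguez Hertz and Wang \cite{RW}. Kalinin and Katok \cite{KK} proved {\em measure rigidity}: every $C^{1+\epsilon}$-action homotopic to $\rho$ preserves an absolutely continuous probability measure. All these results need at least a H\"older continuous derivative. Spatzier and Vinhage, whose classification holds in class $C^2$, point out that the least regularity in which rigidity holds is not known, and that the conjugacy might lose regularity (Section 1 of \cite{SV}).

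We solve this problem for Cartan actions on tori. A single $C^1$-map often has no absolutely continuous invariant probability measure (see Quas \cite{Q}), but perturbing a single map destroys commutation. Nevertheless rigidity fails in a strong sense. Call a Borel set a {\em measurable fundamental domain} of an action if its translates are pairwise disjoint and cover a set of full Lebesgue measure.

\begin{theorem}\label{domain}
Arbitrarily $C^1$-close to any linear Cartan action there is a Cartan $C^1$-action with a measurable fundamental domain. In particular this action preserves no absolutely continuous probability measure and is not $C^1$-conjugate to an affine action.
\end{theorem}

A {\em modulus} is a continuous increasing concave function $\omega$ with $\omega(0)=0$. An action is {\em of class $C^{1,\omega}$} if the derivative of each element has a constant multiple of $\omega$ as a modulus of continuity. Consider the conditions
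$$
\text{(D)}\quad\sum_{n\geq1}\omega(e^{-n})<\infty,
\qquad\qquad
\text{(S)}\quad\sum_{n\geq1}n\,\omega(e^{-n})^2<\infty .
$$
The first is the Dini condition.

\begin{theorem}\label{sharp}
Let $\rho$ be a linear Cartan action, and let $\omega$ be a modulus weaker than every H\"older modulus, that is, $\omega(t)/t^\theta\to\infty$ as $t\to0$ for each $\theta>0$.
\begin{enumerate}
\item Every Cartan action of class $C^{1,\omega}$ modelled on $\rho$ is $C^1$-conjugate to $\rho$ if and only if {\rm(D)} holds.
\item Every such action preserves an absolutely continuous probability measure if and only if {\rm(S)} holds. In that case $g\in W^{1,p}$ for all $p<\infty$, and $g_*\Leb$ is equivalent to $\Leb$.
\end{enumerate}
In both cases the counterexamples can be taken arbitrarily $C^1$-close to $\rho$.
\end{theorem}

For example, let $\omega(t)=(\log\frac1t)^{-1}(\log\log\frac1t)^{-s}$ near $0$. Then differentiable rigidity holds exactly for $s>1$, and measure rigidity exactly for $s>1/2$. The last theorem describes what survives with no condition on the modulus.

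\begin{theorem}\label{survive}
{\rm(1)} Let $\alpha=g\rho g^{-1}$ be a Cartan $C^1$-action. Then $\alpha$ has the Lyapunov exponents of $\rho$ at every point, and $g$ and $g^{-1}$ are H\"older continuous with every exponent less than $1$.

{\rm(2)} Let $\alpha$ be a $C^1$-action of $\Z^k$ on a torus with an Anosov element $f$. Suppose that its linear part has a $\Z^2$-subaction whose nonzero elements are all ergodic. Then Lebesgue almost every forward orbit of $f$ is equidistributed for the measure of maximal entropy. Hence $f$ preserves no absolutely continuous probability measure except possibly this one.
\end{theorem}

Sections \ref{action}--\ref{modulus} contain the examples, and Sections \ref{scales} and \ref{general} contain the positive results.

\section{An action from a product of densities}\label{action}

We look for a measure $\nu$ whose Radon--Nikodym derivatives under $\rho$ are continuous, and move it to the Lebesgue measure by a homeomorphism. Kodama and Matsumoto \cite{KM} obtained measurable fundamental domains for minimal circle diffeomorphisms in this way. In higher dimension the measure controls only the Jacobian. To control the whole derivative we make $\nu$ oscillate essentially in one eigendirection.

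\subsection{The linear action}
Let $|a|$ be the $\ell^1$-norm on $\Z^{d-1}$, and call $a$ a {\em generator} if $|a|=1$. The letters $C$ and $c$ denote positive constants which may change from line to line. Let $\ev_1,\dots,\ev_d$ be unit eigenvectors of $\rho$, with eigenvalues $\lambda_i(a)$. Extend $\chi_i=\log|\lambda_i|$ linearly to $\R^{d-1}$, and write $\partial_i$ for the derivative along $\ev_i$. We use the following standard facts \cite{KK}: every $\rho(a)$ with $a\neq0$ is hyperbolic, no two of the $\chi_i$ are proportional, and $\chi_i(a_i)>0>\chi_j(a_i)$ for $j\neq i$.

The characteristic polynomial of $\rho(a_1)$ is irreducible, since each factor must have a root outside the unit circle. So suitable multiples of the $\ev_i$ are Galois conjugate vectors of algebraic integers. Taking the norm gives
\begin{equation}\label{dioph}
|\xi\cdot\ev_1|\geq c|\xi|^{1-d}\qquad(\xi\in\Z^d\setminus\{0\}).
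\end{equation}
For frequencies, $|\xi|$ is the maximum norm. The {\em degree} of a trigonometric polynomial is the largest norm of its frequencies.

Fix an even multiple $a_*$ of $a_1$ with $\lambda:=\lambda_1(a_*)\geq e$, and put $A=\rho(a_*)$ and $K=3d+2$.

\begin{lemma}\label{freq}
There is an integer $L\geq2$ such that the following holds for all large integers $N$. If $\zeta,\zeta'\in\Z^d$ have norm at most $2e^N$ and $\zeta'\neq0$, then $\xi=\zeta+(A^{\mathsf T})^{KN}\zeta'$ satisfies
$$
|\xi\cdot\ev_1|\geq ce^{(2d+3)N},\qquad
|\xi\cdot\ev_j|\leq Ce^N\ \ (j\geq2),\qquad
2e^N<|\xi|\leq e^{LN}.
$$
\end{lemma}

\begin{proof}
We have $\xi\cdot\ev_j=\zeta\cdot\ev_j+\lambda_j(a_*)^{KN}\zeta'\cdot\ev_j$. The first two bounds follow from (\ref{dioph}) and from $|\lambda_j(a_*)|<1$ for $j\geq2$. The last follows from the first and from $\|A^{KN}\|\leq C\lambda^{KN}$.
\end{proof}

In particular $\xi\neq0$. So for trigonometric polynomials $q_1,q_2$ of degree at most $2e^N$,
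\begin{equation}\label{indep}
\int q_1\cdot(q_2\circ A^{KN})=\int q_1\int q_2 .
\end{equation}
Integrals are taken with respect to $\Leb$ unless another measure is shown.

\subsection{Admissible sequences}
Let $N_m$ ($m\geq1$) be integers with $N_1$ large and $N_{m+1}\geq LN_m$. Let $Q_m$ be positive trigonometric polynomials on $\T^d\times\T^d$ of degree at most $e^{N_m}$. We call the sequence $(N_m,Q_m)$ {\em admissible} if
\begin{equation}\label{adm}
\int Q_m(x,y)\,dy=1,\qquad
\Bigl|\log\frac{Q_m(\rho(a)x,\rho(a)y)}{Q_m(x,y)}\Bigr|\leq\varepsilon_m
\end{equation}
for all $x,y$ and all generators $a$, where $\sum\varepsilon_m\leq1$. Put
$$
P_m(x)=Q_m(x,A^{KN_m}x),\qquad R_m=P_1\cdots P_m,\qquad R_0=1 .
$$
By induction, the frequencies of $R_m-R_{m-1}=R_{m-1}(P_m-1)$ are as in Lemma \ref{freq} with $N=N_m$, and $R_m$ has degree at most $e^{N_{m+1}}$. These sets of frequencies are pairwise disjoint and do not contain $0$. Therefore the $R_m\Leb$ are probability measures which converge weakly to a measure $\nu$, and
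\begin{equation}\label{stable}
\int q\,d\nu=\int qR_m\qquad\text{if $q$ has degree at most $e^{N_{m+1}}$.}
\end{equation}

Let $v_m$ be the trigonometric polynomial of mean zero with $\partial_1v_m=R_m-R_{m-1}$. The right side has at most $Ce^{2dN_m}$ frequencies. Its Fourier coefficients are bounded by its $L^1$-norm, hence by
$\delta_m:=\min(2,\|P_m-1\|_\infty)$.
Dividing them by $2\pi i\,\xi\cdot\ev_1$ and using Lemma \ref{freq}, we get
\begin{equation}\label{small}
\|v_m\|_\infty+\sum_{j\geq2}\|\partial_jv_m\|_\infty
\leq C\delta_me^{-2N_m}\leq\delta_me^{-N_m}.
\end{equation}
So the following series converge uniformly, for $j\geq 2$ and any $a$:
\begin{gather*}
g(x)=x+\sum_m v_m(x)\,\ev_1,\qquad w_j=\sum_m\partial_jv_m,\\
\tau(a,x)=\sum_m\log\frac{P_m(\rho(a)x)}{P_m(x)} .
\end{gather*}
For the last one we use (\ref{adm}) and the fact that $A$ commutes with $\rho(a)$.

\begin{lemma}\label{realize}
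The map $g$ is a homeomorphism with $g_*\nu=\Leb$, and $g^{-1}$ is H\"older continuous with an exponent $\beta>0$ depending only on $\rho$. The action $\alpha=g\rho g^{-1}$ is of class $C^1$, and $D\alpha(a)$ at the point $g(x)$ is given by
\begin{equation}\label{deriv}
\begin{split}
\ev_1&\mapsto\lambda_1(a)e^{\tau(a,x)}\ev_1,\\
\ev_j&\mapsto\lambda_j(a)\ev_j+\bigl(\lambda_j(a)w_j(\rho(a)x)-\lambda_1(a)e^{\tau(a,x)}w_j(x)\bigr)\ev_1\quad(j\geq2).
\end{split}
\end{equation}
On generators, the $C^1$-distance from $\alpha$ to $\rho$ is at most $C(\sum\varepsilon_m+e^{-N_1})$.
\end{lemma}

\begin{proof}
Let $g_m(x)=x+(v_1+\dots+v_m)(x)\ev_1$, regarded as a map of $\R^d$. It preserves each line parallel to $\ev_1$, has derivative $R_m>0$ along it, and moves points by at most $1/2$. So it induces a diffeomorphism of $\T^d$ with Jacobian $R_m$. Hence $(g_m)_*(R_m\Leb)=\Leb$, and in the limit $g_*\nu=\Leb$.

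Let $S$ be a segment of length $r\leq1$ parallel to $\ev_1$, and let $n$ be the least integer with $\lambda^nr\geq2$. Since $R_m\circ A\leq e^{|a_*|}R_m$,
$$
1\leq\operatorname{length}g_m(A^nS)\leq(\lambda e^{|a_*|})^n\operatorname{length}g_m(S).
$$
Thus $g(S)$ has length at least $cr^{1/\beta}$, where $1/\beta=1+|a_*|/\log\lambda$. In particular $g$ is strictly increasing on each of our lines, so it is a homeomorphism. In the basis $\ev_1,\dots,\ev_d$, it preserves the last $d-1$ coordinates and is Lipschitz in them by (\ref{small}). Therefore $g^{-1}$ is $\beta$-H\"older.

Now $g_m^{-1}\to g^{-1}$ uniformly, so $g_m\rho(a)g_m^{-1}\to\alpha(a)$ uniformly. By the chain rule, the derivative of $g_m\rho(a)g_m^{-1}$ at $g_m(x)$ is given by (\ref{deriv}) with $\tau$ and $w_j$ replaced by their $m$-th partial sums. So the derivatives converge uniformly too. This proves (\ref{deriv}), and the distance bound follows from (\ref{adm}) and (\ref{small}).
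\end{proof}

\section{A measurable fundamental domain}\label{fund}

Fix positive numbers $\epsilon_l$ with small sum. For $W\subset\T^d$ write $T(k,W)=\bigcup_{|a|\leq k}\rho(a)W$.

\begin{claim}\label{tower}
There are an admissible sequence with $\varepsilon_l=3\epsilon_l$ and $N_1$ as large as we wish, compact sets $\T^d=W_0\supset W_1\supset\cdots$ of positive Lebesgue measure, and integers $k_1\leq k_2\leq\cdots$ and $n_l\geq\max(l,k_l)$, such that for $l\geq1$:
\begin{enumerate}
\item[(i)] the sets $\rho(a)W_l$, $|a|\leq n_l$, are pairwise disjoint;
\item[(ii)] $e^{\epsilon_{l+1}k_l}\sum_{|a|>n_l}e^{-\epsilon_{l+1}|a|}\leq2^{-l-2}$;
\item[(iii)] $\int_{T(k_m,W_l)}R_l\geq1-2^{1-m}+2^{-l}$ for $1\leq m\leq l$.
\end{enumerate}
\end{claim}

\begin{proof}
Suppose that the data are chosen up to the index $l\geq0$, and write $\epsilon=\epsilon_{l+1}$. By ergodicity, the functions
$$
p_k(x)=\frac{\sum_{|a|\leq k}e^{-\epsilon|a|}1_{W_l}(\rho(a)x)}{\sum_{a}e^{-\epsilon|a|}1_{W_l}(\rho(a)x)}
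$$
are defined almost everywhere, and they increase to $1$. Let $x\in T(k_m,W_l)$ with $m\leq l$. The numerator of $p_{k_m}(x)$ is at least $e^{-\epsilon k_l}$. By (i), the remaining nonzero terms of the denominator have $|a|>n_l$. So $p_{k_m}(x)\geq1-2^{-l-2}$ by (ii), and (iii) gives
\begin{equation}\label{mass}
\int p_{k_m}R_l>1-2^{1-m}+2^{-l-1}.
\end{equation}
Choose $k_{l+1}$ so large that (\ref{mass}) also holds for $m=l+1$. Then choose $n_{l+1}$ so that (ii) holds for $l+1$.

Take a closed ball $B$ such that the sets $\rho(a)B$, $|a|\leq n_{l+1}$, are pairwise disjoint. Let $\psi\geq0$ be a continuous function supported in $B$ with $\int\psi=1$. For $s>0$ and a continuous function $u\colon\T^d\to[0,1]$ equal to $1$ on $W_l$, put
$$
Q(x,y)=\frac{s+\sum_ae^{-\epsilon|a|}u(\rho(a)x)\,\psi(\rho(a)y)}{s+\sum_ae^{-\epsilon|a|}u(\rho(a)x)} .
$$
This is continuous and positive. Applying a generator to $x$ and $y$ changes the logarithms of the numerator and of the denominator by at most $\epsilon$ each. So $Q$ satisfies (\ref{adm}) with the bound $2\epsilon$.

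Let $Z_k$ be the set of $(x,y)$ such that $\rho(a)x\in W_l$ and $\rho(a)y\in B$ for some $|a|\leq k$. Then
$$
\int1_{Z_k}(x,y)Q(x,y)\,dy\geq
\frac{\sum_{|a|\leq k}e^{-\epsilon|a|}1_{W_l}(\rho(a)x)}{s+\sum_ae^{-\epsilon|a|}u(\rho(a)x)} .
$$
The right side increases to $p_k(x)$ as $s$ decreases to $0$ and $u$ decreases to $1_{W_l}$. By (\ref{mass}), we can fix $s$ and $u$ so that
\begin{equation}\label{mass2}
\iint_{Z_{k_m}}R_l(x)Q(x,y)\,dx\,dy>1-2^{1-m}+2^{-l-1}\qquad(1\leq m\leq l+1).
\end{equation}
Let $Q_{l+1}$ be a Fej\'er mean of $Q$ of high order. It is positive, it satisfies (\ref{mass2}), and it satisfies (\ref{adm}) with the bound $3\epsilon$.

Finally, put $W_{l+1}=W_l\cap A^{-KN}B$, where $N=N_{l+1}$ is to be chosen. Condition (i) holds by the choice of $B$. Moreover $x\in T(k,W_{l+1})$ if and only if $(x,A^{KN}x)\in Z_k$. The function $1_{Z_k}(x,y)R_l(x)Q_{l+1}(x,y)$ is a finite sum of products of a bounded function of $x$ and a bounded function of $y$. Since $A$ is mixing, $\int_{T(k,W_{l+1})}R_{l+1}$ converges to the integral of this function as $N\to\infty$. So (iii) holds for large $N$, and it shows that $W_{l+1}$ has positive measure. We also take $N$ large enough for admissibility.
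\end{proof}

Let $W=\bigcap_lW_l$. By (i), all the sets $\rho(a)W$ are pairwise disjoint. The closed set $T(k_m,W_l)$ has measure at least $1-2^{1-m}$ for $R_{l'}\Leb$ whenever $l'\geq l\geq m$, hence also for $\nu$. Letting $l\to\infty$ gives $\nu(T(k_m,W))\geq1-2^{1-m}$. Therefore $\bigcup_a\rho(a)W$ has full $\nu$-measure, and $g(W)$ is a measurable fundamental domain for the action of Lemma \ref{realize}.

This action is as close to $\rho$ as we wish, so it is a Cartan action. An invariant probability measure must vanish on $g(W)$ and its translates, so it is singular. This proves Theorem \ref{domain}.

\section{Examples with a prescribed modulus}\label{modulus}

Let $\omega$ be as in Theorem \ref{sharp}, and suppose that
\begin{equation}\label{diverge}
\sum_nn^{p-1}\omega(e^{-n})^p=\infty,
\end{equation}
where $p=1$ or $p=2$. We take for $\nu$ a generalized Riesz product whose factors vary slowly along the orbits of $\rho$.

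\subsection{Step I: slowly varying polynomials}

\begin{lemma}\label{slow}
For each large $N$ there is a real trigonometric polynomial $\phi$ on $\T^d$ of degree at most $e^N$ such that, for all generators $a$,
$$
|\phi|\leq1,\qquad\int\phi=0,\qquad\int\phi^2\geq c,\qquad|\phi\circ\rho(a)-\phi|\leq C/N .
$$
\end{lemma}

\begin{proof}
Let $n=\lfloor c_0N\rfloor$ with $c_0>0$ small. Choose $r$ so that $\#\{a:|a|<n\}$ times the volume of a ball of radius $2r$ equals $1/2$. Let $V$ be the volume of a ball of radius $r$, and put $s=V\cdot\#\{a:|a|\leq n/2\}$. Then $c\leq s\leq1/2$.

For $a\neq b$ the integer matrix $\rho(a)-\rho(b)$ is nonsingular, so it preserves $\Leb$. Hence
\begin{multline*}
\int\Leb\bigl(\rho(-a)B(z,r)\cap\rho(-b)B(z,r)\bigr)\,dz\\
=\int\Leb\bigl(B(\rho(a)x,r)\cap B(\rho(b)x,r)\bigr)\,dx=V^2 .
\end{multline*}
By inclusion and exclusion, there is $z$ such that $\bigcup_{|a|\leq n/2}\rho(-a)B(z,r)$ has measure at least $s-s^2/2\geq s/2$.

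Let $u\colon\T^d\to[0,1]$ be $1/r$-Lipschitz, equal to $1$ on $B(z,r)$ and to $0$ outside $B(z,2r)$. Put
$$
\psi(x)=\max_a\,(1-|a|/n)_+\,u(\rho(a)x).
$$
Then $|\psi\circ\rho(a)-\psi|\leq1/n$ for generators $a$. Also $\psi=0$ on a set of measure at least $1/2$, and $\psi\geq1/2$ on a set of measure at least $s/2$. So the variance of $\psi$ is at least $c$. If $c_0$ is small, the Lipschitz constant of $\psi$ is at most $C^n/r\leq e^{N/2}$. Thus its Fej\'er mean of order $\lfloor e^N\rfloor$ differs from it by at most $CNe^{-N/2}$. Let $\phi$ be this Fej\'er mean minus its integral.
\end{proof}

\subsection{Step II: the amplitudes}
Let $N_m=L^{m-1}N_1$ and $\kappa=\beta/(2L)$, with $\beta$ as in Lemma \ref{realize}. Put
$$
s_m=\omega(e^{-N_m/\kappa}),\qquad t_m=N_m(s_m-s_{m+1}).
$$
Since $\omega$ is monotone, (\ref{diverge}) gives $\sum(N_ms_m)^p=\infty$. We have $N_ms_m=\sum_{l\geq m}L^{m-l}t_l$, so $\sum t_m^p=\infty$ by Young's inequality. We can therefore choose numbers $b_m$ with
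$$
0\leq b_m\leq\min(t_m,1/2),\qquad b_m\to0,\qquad\sum b_m^p=\infty .
$$
Let $\phi_m$ be given by Lemma \ref{slow} for $N=N_m$, and set $Q_m(x,y)=1+b_m\phi_m(y)$. For large $N_1$ this sequence is admissible, with $\varepsilon_m=Cb_m/N_m$. The resulting action $\alpha$ tends to $\rho$ as $N_1\to\infty$.

\begin{claim}
The action $\alpha$ is of class $C^{1,\omega}$.
\end{claim}

\begin{proof}
Let $U$ be one of the functions $w_j$ or $\tau(a,\cdot)$, with $a$ a generator. By (\ref{adm}) and (\ref{small}), the $m$-th term of its series is bounded by $Cb_m/N_m\leq C(s_m-s_{m+1})$. By Bernstein's inequality, this term is $Ce^{LN_m}$-Lipschitz.

Suppose that $\dist(g(x),g(y))=e^{-n}$, with $n>0$ real. Then $\dist(x,y)\leq Ce^{-\beta n}$. We use the Lipschitz bound for $N_m<\kappa n$ and the uniform bound for the other terms:
$$
|U(x)-U(y)|\leq Ce^{-\beta n/2}+C\sum_{N_m\geq\kappa n}(s_m-s_{m+1})\leq C\omega(e^{-n}).
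$$
The last inequality uses that $\omega$ is weaker than every H\"older modulus. The same bound holds for $w_j\circ\rho(a)$, and the claim follows from (\ref{deriv}).
\end{proof}

\subsection{Step III: the measure}
We follow the classical argument for Riesz products (Chapter V of \cite{Z}). Put $X_m=\phi_m\circ A^{KN_m}$ and $\mu_m=b_m\int\phi_m^2\geq cb_m$. If $q$ has degree at most $e^{N_m}$, then (\ref{indep}) and (\ref{stable}) give
\begin{equation}\label{moments}
\int qX_m=0,\qquad
\int qX_m\,d\nu=\int qR_{m-1}(X_m+b_mX_m^2)=\mu_m\int q\,d\nu .
\end{equation}

Let $p=1$. By (\ref{moments}), the positive polynomial $\prod_{m\leq M}(1+X_m/2)$ has integral $1$ for $\Leb$, while its integral for $\nu$ is $\prod_{m\leq M}(1+\mu_m/2)\to\infty$. So $\nu$ is not bounded by a multiple of $\Leb$. Since $\nu(E)=\Leb(g(E))$, the map $g$ is not Lipschitz. Any other conjugacy differs from $g$ by an affine map, so $\alpha$ is not $C^1$-conjugate to $\rho$.

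Let $p=2$, and put $B_M=\sum_{m\leq M}b_m^2$. By (\ref{moments}), the $X_m$ are uncorrelated for both $\Leb$ and $\nu$. So $\sum_{m\leq M}b_mX_m$ has variance at most $B_M$ for both measures. Its mean is $0$ for $\Leb$ and at least $cB_M$ for $\nu$. As $B_M\to\infty$, Chebyshev's inequality shows that $\nu$ is singular.

Suppose that some $\alpha(a)$, $a\neq0$, preserves an absolutely continuous probability measure. Then $\rho(a)$ preserves a probability measure $\mu\ll\nu$. The Fourier coefficients of $R_m-R_{m-1}$ are bounded by $b_m$, so those of $\nu$ tend to $0$ at infinity. Approximating $d\mu/d\nu$ in $L^1(\nu)$ by trigonometric polynomials, we see that the same holds for $\mu$. But $\hat\mu$ is constant on the orbits of $\rho(a)^{\mathsf T}$ in $\Z^d\setminus\{0\}$, and these orbits are infinite. So $\mu=\Leb$, which contradicts the singularity of $\nu$.

This proves that (D) and (S) are necessary in Theorem \ref{sharp}.

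\section{Distortion between two scales}\label{scales}

Now let $\alpha=g\rho g^{-1}$ be any Cartan action of class $C^{1,\omega}$, with no condition on the modulus $\omega$. This includes every Cartan $C^1$-action. Constants may depend on $\alpha$. The maps $g$ and $g^{-1}$ are H\"older with some exponent $\beta>0$ (Theorem 19.1.2 of \cite{KH}).

Fix $i$, and write $\ev$, $\lambda(a)$ and $\chi$ for $\ev_i$, $\lambda_i(a)$ and $\chi_i$. The map $g$ sends the lines $x+\R\ev$ to the unstable leaves of $\alpha(a_i)$. These are $C^1$-curves tangent to a continuous $\alpha$-invariant line field $F=F_i$. The fields $F_j$ with $j\neq i$ lie in the stable bundle of $\alpha(a_i)$. Therefore $F_1,\dots,F_d$ are everywhere linearly independent. Put
$$
\tau(a,x)=\log\bigl\|D\alpha(a)|_{F(g(x))}\bigr\|-\chi(a).
$$

\begin{lemma}\label{eta}
There are $C>0$ and $0<\kappa<1$ such that, with
$\eta(N)=C(\omega(e^{-\kappa N})+e^{-\kappa N})$,
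the following holds for large $N$. If $\dist(x,y)\leq e^{-N/2}$ and $a$ is a generator, then
$$
\angle\bigl(F(g(x)),F(g(y))\bigr)\leq\eta(N),\qquad|\tau(a,x)-\tau(a,y)|\leq\eta(N).
$$
\end{lemma}

\begin{proof}
Choose a power $f$ of $\alpha(a_i)$ whose derivative at least halves the angle between $F$ and any line sufficiently close to $F$. For $0\leq n\leq cN$ the points $f^{-n}g(x)$ and $f^{-n}g(y)$ are within $e^{-\beta N/4}$ of each other. Let $\theta_n$ be the angle between the values of $F$ at these two points. It is small by uniform continuity, so
$\theta_{n-1}\leq\theta_n/2+C\omega(e^{-\beta N/4})$.
Iterating gives the first bound, and the second follows from the first.
\end{proof}

\subsection{The main estimate}
For a compact interval $I\subset\R$, let $\ell(x,I)$ be the length of the arc $g(x+I\ev)$, and put
$$
D(x,I)=\log\frac{\ell(x,I)}{|I|}.
$$
We record three properties of $D$. First, by the mean value theorem,
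\begin{equation}\label{move}
D(\rho(a)x,\lambda(a)I)=D(x,I)+\tau(a,x')\qquad\text{for some }x'\in x+I\ev .
\end{equation}

Second, there is a constant $B$ such that, for large $N$,
\begin{equation}\label{near}
|D(x,I)-D(y,I)|\leq C\eta(N)
\end{equation}
whenever $e^{-3N}\leq|I|\leq e^{-N/2}$ and $\dist(x,y)\leq e^{-BN}$. Indeed, by Lemma \ref{eta} the length of each of the two arcs is $1+O(\eta(N))$ times that of its chord. The chords have length at least $ce^{-3N/\beta}$, and they differ by at most $Ce^{-\beta BN}$. So it suffices to take $\beta B=3/\beta+1$.

Third, $\int\ell(x,I)\,dx$ is finite, depends only on $|I|$, and is additive and monotone. So it is proportional to $|I|$, that is,
\begin{equation}\label{mean}
\int e^{D(x,I)}\,dx\quad\text{does not depend on $I$.}
\end{equation}

In the next lemma we move along the hyperplane $\ker\chi$, a device which goes back to Katok and Spatzier \cite{KS1}. The intervals stay very short along the whole path, so we never need to sum the modulus over large scales.

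\begin{lemma}\label{key}
If $N$ is large, $J\subset I$ and $e^{-2N}\leq|J|\leq|I|\leq e^{-N}$, then for all $x$,
$$
|D(x,J)-D(x,I)|\leq CN\eta(N).
$$
\end{lemma}

\begin{proof}
Write $\Delta(x;J,I)=D(x,J)-D(x,I)$. By (\ref{mean}), this is neither positive for all $x$ nor negative for all $x$. So it is enough to bound its oscillation in $x$.

Fix $j\neq i$, and let $x,y\in\T^d$. We can write
$$
y=x+t\ev_j+z\pmod{\Z^d},\qquad|t|\leq e^{CN},\quad\|z\|\leq e^{-BN}.
$$
To see this, represent $\rho(-na_j)(y-x)$ by a bounded vector, split off its $\ev_j$-component, and apply $\rho(na_j)$, where $n/N$ is about a large constant. By (\ref{near}), the values of $\Delta(\,\cdot\,;J,I)$ at $y$ and at $y'=x+t\ev_j$ differ by at most $C\eta(N)$.

Since $\chi_j$ is not proportional to $\chi$, there is a ray in $\ker\chi$ along which $\chi_j\to-\infty$. Following it at bounded distance, we get a path $0=b_0,b_1,\dots,b_M$ in $\Z^{d-1}$, whose steps are generators, with
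$$
M\leq CN,\qquad|\chi(b_m)|\leq C,\qquad|t|e^{\chi_j(b_M)}\leq e^{-BN}.
$$
All the intervals $\lambda(b_m)J$ and $\lambda(b_m)I$ have length between $e^{-3N}$ and $e^{-N/2}$. By (\ref{move}) and Lemma \ref{eta}, the quantity
$$
\Delta\bigl(\rho(b_m)x;\lambda(b_m)J,\lambda(b_m)I\bigr)
$$
changes by at most $\eta(N)$ at each step. The same holds with $y'$ in place of $x$. For $m=M$ the two quantities differ by at most $C\eta(N)$, by (\ref{near}). Hence for $m=0$ they differ by at most $CN\eta(N)$.
\end{proof}

Put $r_k=2^{-2^k}$, and let $\gamma_k$ be the bound of Lemma \ref{key} for $N=2^k\log2$. It applies to nested intervals with lengths in $[r_{k+1},r_k]$, for all $k$ from some $k_0$ on. We always have $\gamma_k=o(2^k)$. Since $\omega$ is monotone, (D) implies $\sum\gamma_k<\infty$, and (S) implies $\sum\gamma_k^2<\infty$. Note also that $D$ is bounded on intervals of length $r_{k_0}$.

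\subsection{An arbitrary modulus}
If $|I|=e^{-n}$, a chain of nested intervals gives
\begin{equation}\label{sublinear}
|D(x,I)|\leq C+\sum_{k\geq k_0,\ r_k\geq|I|}\gamma_k=o(n),
\end{equation}
uniformly in $x$. Let $y=x+\sum t_i\ev_i$ be close to $x$. Then $g(y)-g(x)$ is a sum of $d$ chords. The $i$-th chord has length $|t_i|^{1+o(1)}$ and is almost parallel to $F_i(g(x))$. Since the $F_i$ are independent,
$$
\dist(g(x),g(y))=\dist(x,y)^{1+o(1)}
$$
uniformly. So $g$ and $g^{-1}$ are H\"older with every exponent less than $1$.

Next, fix $a$ and let $I=[0,e^{-C'n}]$. If $C'$ is large, the images of $I$ along a shortest path from $0$ to $na$ have lengths between $e^{-2C'n}$ and $e^{-n}$. Summing (\ref{move}) along the path and using (\ref{sublinear}), we get
$$
\tau(na,x)=D(\rho(na)x,\lambda(na)I)-D(x,I)+o(n)=o(n).
$$
Thus the exponent of $\alpha(a)$ along $F_i$ equals $\chi_i(a)$ at every point. This proves Theorem \ref{survive}(1).

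\subsection{Condition (D)}
If $\sum\gamma_k<\infty$, then $D(x,[0,t])$ converges uniformly as $t$ decreases to $0$. So the norm of $(g(x+t\ev)-g(x))/t$ converges uniformly to a positive limit. This vector depends continuously on $t$, and its direction tends uniformly to the line $F(g(x))$. Therefore the vector itself converges uniformly. Hence $\partial_ig$ exists, is continuous, and spans $F_i\circ g$. As this holds for each $i$, the homeomorphism $g$ is a $C^1$-diffeomorphism.

\subsection{Condition (S)}
Suppose that $\sum\gamma_k^2<\infty$. Fix $x$, and divide $[0,1]$ into intervals $I$ of length $r_k$. Let $M_k$ be the function on $[0,1]$ which equals $e^{D(x,I)}$ on each such $I$. Then $(M_k)$ is the martingale of the arc length measure $\ell(x,\cdot)$.

The ratio $M_{k+1}/M_k$ has mean $1$ on each $I$, and its logarithm is at most $\gamma_k$ in absolute value. The $\gamma_k$ are bounded. So for $1<p<\infty$, Taylor's formula shows that the mean of $(M_{k+1}/M_k)^p$ on $I$ is at most $1+C_p\gamma_k^2$. Hence
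$$
\int_0^1M_k^p\leq C_p\prod_{l\geq k_0}(1+C_p\gamma_l^2)<\infty,
$$
uniformly in $k$ and $x$. Thus $g$ is absolutely continuous on every line parallel to $\ev_i$, and $\partial_ig\in L^p(\T^d)$ by Fubini's theorem. As this holds for each $i$, we have $g\in W^{1,p}$.

A continuous map in $W^{1,p}$ with $p>d$ sends null sets to null sets \cite{MM}. So $(g^{-1})_*\Leb$ is absolutely continuous. It is quasi-invariant under $\rho$, hence equivalent to $\Leb$ by ergodicity. Therefore the $\alpha$-invariant measure $g_*\Leb$ is equivalent to $\Leb$. This completes the proof of Theorem \ref{sharp}.

\section{General Anosov actions on tori}\label{general}

In this section $\rho$ is an affine action of $\Z^k$ on a torus, whose linear part has a $\Z^2$-subaction with ergodic nonzero elements. Let $\tau$ be a continuous real cocycle, so that $\tau(a+b,x)=\tau(a,x)+\tau(b,\rho(a)x)$. For an invariant probability measure $\mu$, the map $a\mapsto\int\tau(a,\cdot)\,d\mu$ is additive. Denote its linear extension to $\R^k$ by $\tau_\mu$.

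\begin{lemma}\label{cocycle}
We have $\tau_\mu=\tau_{\Leb}$ for every $\rho$-invariant probability measure $\mu$.
\end{lemma}

\begin{proof}
We argue by induction on the dimension of the torus, starting from dimension $0$. Let $H$ be a minimal nontrivial subtorus invariant under the linear part. Let $\mu'$ be the convolution of $\mu$ with the Haar measure of $H$. Averaging $\tau$ over $H$ gives a continuous cocycle on the quotient torus, so $\tau_{\mu'}=\tau_{\Leb}$ by induction. It remains to show that $\tau_\mu=\tau_{\mu'}$.

By minimality, the action on the Lie algebra of $H$ is irreducible over $\mathbb Q$, so it generates a number field. The Lie algebra is thus a sum of invariant lines and planes $V$, on each of which $a$ acts by a similarity of ratio $e^{\chi_V(a)}$ for a suitable inner product. Each $V$ is dense in $H$, again by minimality. Two of the functionals $\chi_V$ are linearly independent. Otherwise the image of our $\Z^2$ under $(\chi_V)_V$, which is discrete, would lie in a line. Some nonzero element of $\Z^2$ would then have only eigenvalues of modulus $1$ on $H$. By Kronecker's theorem it would not be ergodic.

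Fix $V$ with $\chi=\chi_V\neq0$. Let $\mu_r$ be the convolution of $\mu$ with the normalized volume of the ball of radius $r$ in $V$. Then $\mu_r\to\mu$ as $r\to0$, and $\mu_r\to\mu'$ as $r\to\infty$. Put $\Phi(a)=\int\tau(a,\cdot)\,d\mu_1$. The cocycle identity gives
\begin{equation}\label{increment}
\Phi(a+b)-\Phi(a)=\int\tau(b,\cdot)\,d\mu_{\exp\chi(a)} .
\end{equation}
In particular $\Phi$ is Lipschitz.

Let $z\in\ker\chi$, and let $z_n\in\Z^k$ be at bounded distance from $nz$. Join $0$ to $z_n$ by a path of $O(n)$ unit steps on which $|\chi|\leq C$. Given $\epsilon>0$, choose $b$ with $\chi(b)$ large, and sum (\ref{increment}) along the translates of the path by $\pm b$. This gives
\begin{align*}
\Phi(z_n+b)-\Phi(b)&=n\tau_{\mu'}(z)+O(\epsilon n+1),\\
\Phi(z_n-b)-\Phi(-b)&=n\tau_{\mu}(z)+O(\epsilon n+1).
\end{align*}
The left sides differ by $O(|b|)$. Letting $n\to\infty$ and then $\epsilon\to0$, we get $\tau_\mu=\tau_{\mu'}$ on $\ker\chi$. This holds for two different hyperplanes, so $\tau_\mu=\tau_{\mu'}$.
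\end{proof}

Let $\alpha$ and $f=\alpha(a_0)$ be as in Theorem \ref{survive}(2). By the Franks--Manning theorem (Theorem 18.6.1 of \cite{KH}) and \cite{W}, we have $\alpha=g\rho g^{-1}$ with $\rho$ affine. The unstable bundle $E^u$ of $f$ is $\alpha$-invariant, so
$$
\tau(a,x)=\log\bigl|\det D\alpha(a)|_{E^u(g(x))}\bigr|
$$
is a continuous cocycle. Put $\Lambda=\tau_{\Leb}(a_0)$.

Let $\mu$ be a probability measure invariant under $\rho(a_0)$. By the cocycle identity, $\int\tau(a_0,\cdot)\,d\mu$ does not change when $\mu$ is replaced by $\rho(b)_*\mu$. Averaging over $b$ in large cubes and applying Lemma \ref{cocycle}, we see that this integral equals $\Lambda$. By Ruelle's inequality, every $f$-invariant measure therefore has entropy at most $\Lambda$.

On the other hand, for a $C^1$ Anosov diffeomorphism and Lebesgue almost every point, each limit $m$ of the empirical measures of the forward orbit has entropy at least $\int\log|\det Df|_{E^u}|\,dm$ (see \cite{CCE} and Theorem F of \cite{CYZ}). In our case this integral is $\Lambda$. So every such limit is the unique measure of maximal entropy, $g_*\Leb$. Integrating against an absolutely continuous invariant probability measure shows that such a measure must equal $g_*\Leb$. This proves Theorem \ref{survive}(2).

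\end{document}
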